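\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linktoc=page,urlcolor=blue,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DR}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bfseries\Large Nonexistence and classification\\
for the critical $p$-Laplace equation in the plane:\\
simply connected domains and entire solutions}
\author{Claude}
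\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1<p<2$ and $p^*=\frac{2p}{2-p}$. We show that the equation
\begin{equation*}
-\Delta_pu=|u|^{p^*-2}u
\end{equation*}
has no nontrivial finite energy solution with zero boundary values in any simply connected domain
$\Omega\subsetneq\R^2$. The domain may be rough or unbounded, and the solution may change sign. We also
show that the only nontrivial finite energy solutions in $\R^2$ are the Aubin--Talenti bubbles and
their opposites. The analogues of both statements for the Laplacian in dimension $N\geq3$ are false.
The proof compares the stress field of a solution with that of its tangent bubble at each point. The
quasiconformal reduction recently introduced by Mercuri applies to the difference, and makes possible an
index count in the manner of Hopf. As a consequence, the energy lost by a Palais--Smale sequence in the
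plane is an integer multiple of the energy of one bubble.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section[Introduction: a Hopf-type index principle and main results]{Introduction: a Hopf-type index
principle\\ and main results}
\label{sec:intro}

This paper is concerned with the role of the topology of a planar domain $\Omega$ in the problem
\begin{equation}
\label{eq:main}
-\Delta_pu=|u|^{p^*-2}u\quad\mbox{in }\Omega,\qquad u\in\DR^{1,p}_0(\Omega).
\end{equation}
Here $1<p<2$, $p^*=\frac{2p}{2-p}$, and $\DR_0^{1,p}(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in
\begin{equation*}
\DR^{1,p}(\R^2)=\{u\in L^{p^*}(\R^2):\ \nabla u\in L^p(\R^2)\}.
\end{equation*}
Solutions are understood in the weak sense, and are extended by zero outside $\Omega$.

For the Laplacian in dimension $N\geq3$, the critical problem has no nontrivial solution in a smooth
bounded star-shaped domain, by Pohozaev \cite{Pohozaev}, and has a positive one when the domain has
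nontrivial homology with $\mathbb Z_2$ coefficients, by Bahri and Coron \cite{BahriCoron}.
Brezis \cite{Brezis} asked whether star-shaped can be replaced by contractible. The answer is no, as
shown by Dancer \cite{Dancer}, Ding \cite{Ding89} and Passaseo \cite{Passaseo}. Their domains are obtained,
roughly speaking, by removing a set of small capacity from a domain with nontrivial topology. This cannot be
done in the plane, where a cut across an annulus has $p$-capacity bounded from below. Molle and
Passaseo \cite{MollePassaseo1,MollePassaseo2} proved nonexistence, for supercritical powers, in certain
thin planar domains which are not star-shaped, and raised the question whether in dimension two Pohozaev's
theorem extends to all contractible domains. We prove that it does for the critical exponent.

A second question concerns $\Omega=\R^2$. The positive solutions are then known to be the bubbles of Aubin and
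Talenti. Sign-changing entire solutions exist for $p=2$ and $N\geq3$, by Ding \cite{Ding86}, and for every
$1<p<N$ if $N\geq4$, by Clapp and L\'opez Rios \cite{ClappLopezRios}. To our knowledge it was not known
whether they exist in the plane. We prove that they do not.

\subsection*{A Hopf-type index principle}

Throughout the paper
\begin{equation*}
p'=\frac p{p-1}>2,\qquad \alpha=\frac{2-p}p,\qquad \beta=\frac{2-p}{p-1}=\alpha p',\qquad
\kappa=(2\alpha^{p-1})^{1/p}.
\end{equation*}
For $b=(y,\lambda)$ in the half-space $\HH=\R^2\times(0,\infty)$ we put
\begin{equation}
\label{eq:bubble}
V_b(x)=\lambda+\frac{|x-y|^{p'}}{p'\lambda^{p'-1}},\qquad U_b=\Big(\frac\kappa{V_b}\Big)^{\alpha}.
\end{equation}
The $U_b$ are the bubbles, and we use the same name for the $V_b$. A positive solution $u$ is likewise
written as $u=(\kappa/v)^\alpha$. In these variables the stress field of a bubble is affine,
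\begin{equation*}
|\nabla V_b|^{p-2}\nabla V_b=\frac{x-y}\lambda ,
\end{equation*}
and exactly one bubble is tangent to $v$ at each point $x$.

Let $\varphi$ be the difference between $v$ and a bubble, and $w$ the difference between their stress
fields, in complex notation. We shall see that
\begin{equation*}
\begin{cases}
\LL w=a_1w+a_2\varphi,\\
\LL\varphi=a_3w,
\end{cases}
\qquad \LL=\bar\partial-\mu\,\partial,\qquad |\mu|\leq\frac{2-p}p,
\end{equation*}
with locally bounded $a_j$, even where the equation is singular. Systems of this form are the subject
of the quasiconformal reduction principle of Mercuri \cite{M1,M2}, which was in turn inspired by
Alessandrini \cite{Alessandrini}. One passes to
\begin{equation*}
\RR=w-\omega\varphi ,
\end{equation*}
where $\omega$ solves a Riccati-type equation, and $\RR$ turns out to be a holomorphic function up to a
quasiconformal change of variable and a nonvanishing factor. A Gronwall argument then carries the order of a
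zero from $\RR$ back to $w$. This device, and the choice of the stress field as the unknown, are taken
from \cite{M2}, where they yield unique continuation. There a solution is compared with zero. Here it is
compared with a three-parameter family, and the operator $\LL$ is the same for all members of the family.

We obtain an order of contact $n(x)\geq1$ between $v$ and its tangent bubble at $x$. The points where
$n(x)\geq2$ are isolated, and the sum of $n(x)-1$ over the points enclosed by a curve is a winding number
along that curve. On the other hand, we show that this winding number equals $-2$ along each level curve
close to the boundary. In a simply connected domain these two facts are incompatible.

The count follows the pattern of Hopf's theorem on spheres of constant mean curvature \cite{Hopf}. The idea
of comparing a solution with the tangent member of a family of model solutions is due, in the smooth
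uniformly elliptic setting, to G\'alvez and Mira \cite{GalvezMira}, and was applied by Mira \cite{Mira} to
overdetermined problems in discs. The function $v$, and the quantities $P$ and $E$ of
Section \ref{sec:stress}, are familiar from the integral method of Obata \cite{Obata}; see Serrin and
Zou \cite{SerrinZou}, Ciraolo, Figalli and Roncoroni \cite{CFR}, and Catino, Monticelli and
Roncoroni \cite{CMR}.

Two points require new arguments. The Hessian of $v$, on which Hopf's differential would be built, need not be
continuous at critical points, and we replace it by a function of two points. Moreover, we have neither a
second boundary condition nor a smooth boundary. The winding number is computed instead from the topology of
the nodal sets of $v-V_b$, which we control through the convexity of $b\mapsto V_b(x)$.

\subsection*{Nonexistence in simply connected domains}

\begin{thmletter}[Nonexistence]
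\label{thm:nonex}
Let $1<p<2$ and let $\Omega\neq\R^2$ be a simply connected planar domain. Then $u\equiv0$ is the only
solution of \eqref{eq:main}.
\end{thmletter}

For nonnegative solutions, nonexistence was known in smooth bounded star-shaped domains, by Guedda and
V\'eron \cite{GueddaVeron}, and in the half-plane, by Mercuri and Willem \cite{MercuriWillem}. The sign
condition was removed in both cases in \cite[Theorems B and C]{M1}. These results rest on identities of
Pohozaev type, and hence on the shape of the domain. Theorem \ref{thm:nonex} contains them, and seems to be
new even for positive solutions in smooth bounded domains.

The topological assumption cannot be dropped. In an annulus, radial functions embed compactly into
$L^{p^*}$, and minimisation gives a positive solution. Our proof does not cover supercritical powers, since it
needs the bubbles to be exact solutions, and that part of the question of Molle and Passaseo is left open.
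Theorem \ref{thm:nonex} is proved in Section \ref{sec:liouville}.

\subsection*{Classification of entire solutions}

\begin{thmletter}[Classification]
\label{thm:class}
Let $1<p<2$ and let $u\in\DR^{1,p}(\R^2)$ be a nontrivial solution of
\begin{equation*}
-\Delta_pu=|u|^{p^*-2}u\qquad\mbox{in }\R^2 .
\end{equation*}
Then $u=U_b$ or $u=-U_b$ for some $b\in\HH$.
\end{thmletter}

For positive solutions this is due to Damascelli, Merch\'an, Montoro and Sciunzi \cite{DMMS} and
V\'etois \cite[Corollary 1.3]{Vetois}, and for radial ones to Farina, Mercuri and
Willem \cite[Proposition 1.3]{FMW}. What we add, in Section \ref{sec:liouville}, is that a solution cannot
change sign.

\subsection*{Global compactness}

Let $\Omega\subset\R^2$ be a smooth bounded domain, $a\in L^{2/p}(\Omega)$, and
\begin{equation*}
J_\Omega(u)=\int_\Omega\frac{|\nabla u|^p}p+a\frac{|u|^p}p-\frac{|u|^{p^*}}{p^*}\,dx,\qquad
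u\in W^{1,p}_0(\Omega).
\end{equation*}
We denote by $S$ the best constant in $S\|u\|_{p^*}^p\leq\|\nabla u\|_p^p$.

\begin{thmletter}[Quantisation of the energy]
\label{thm:compact}
Let $1<p<2$ and let $(u_n)$ be a Palais--Smale sequence for $J_\Omega$ at a level $c$. Along a
subsequence, there are a critical point $u_0$ of $J_\Omega$, an integer $k\geq0$, signs $\sigma_i\in\{\pm1\}$
and parameters $b_n^i=(y_n^i,\lambda_n^i)\in\Omega\times(0,\infty)$, $i=1,\dots,k$, such that
$\lambda_n^i\to0$, $\dist(y_n^i,\partial\Omega)/\lambda_n^i\to\infty$, and
\begin{equation*}
\Big\|\nabla\Big(u_n-u_0-\sum_{i=1}^k\sigma_iU_{b_n^i}\Big)\Big\|_p\to0,\qquad
c=J_\Omega(u_0)+\frac k2\,S^{2/p}.
\end{equation*}
If $\Omega$ is simply connected and $a=0$, then $u_0=0$.
\end{thmletter}

The planar version of Struwe's theorem \cite{Struwe}, with unspecified entire solutions as profiles,
is \cite[Theorem D]{M1}. Theorem \ref{thm:compact} identifies the profiles for arbitrary sign-changing
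sequences. It is deduced in Section \ref{sec:compact}.

\section{A Beltrami-type system for the relative stress field}
\label{sec:stress}

This section describes the contact between a positive solution and a bubble. We first collect the
regularity results that we need, and establish the decay at infinity.

\subsection*{Regularity and decay}

We use three known facts.

\begin{enumerate}
\item[(R1)] A solution $u$ of \eqref{eq:main} is bounded, and $|x|^\alpha u(x)\to0$ as $|x|\to\infty$. Indeed
$|u|$ is a subsolution in $\R^2$, and Moser's iteration gives
\begin{equation*}
\sup_{B_r}|u|\leq Cr^{-\alpha}\|u\|_{L^{p^*}(B_{2r})}
\end{equation*}
on every disc for which the last norm is below a constant depending on $p$; see \cite{Serrin} and
\cite[Appendix E]{Peral}. One applies this to small discs and to $B_{|x|/4}(x)$. Bounded solutions of
$p$-Laplace equations with bounded right-hand side satisfy interior $C^{1,\gamma}$
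estimates \cite{DiBenedetto,Tolksdorf}. In particular $u$ is real analytic where $u\neq0$ and $\nabla u\neq0$.

\item[(R2)] Let $\Omega$ be simply connected, and let $h\in\DR^{1,p}_0(\Omega)$ satisfy $-\Delta_ph=g$ in
$\Omega\cap B_{2r}$, with $h$ and $g$ bounded there. Then the extension of $h$ by zero is H\"older continuous
in $B_r$, with a bound depending only on $p$, $r$ and the bounds for $h$ and $g$. This is the Wiener-type
estimate of \cite{GariepyZiemer}, see also \cite[Chapter 4]{MalyZiemer}. It applies because every component
of $\R^2\setminus\Omega$ is unbounded, and a continuum of diameter $\rho$ has $p$-capacity at least
$c\rho^{2-p}$ when $1<p<2$.

\item[(R3)] If $h\in C^1$ and $\Delta_ph$ is locally bounded, then $|\nabla h|^{p-2}\nabla h\in
W^{1,2}_{\rm loc}$, by Cianchi and Maz'ya \cite[Theorem 2.1]{CianchiMazya}; see also \cite[Lemma 2.1]{M2}.
\end{enumerate}

From here to the end of Section \ref{sec:boundary} we assume that
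\begin{equation}
\label{eq:H}
\begin{gathered}
D\neq\R^2\mbox{ is a simply connected domain, and}\\
u\mbox{ is a positive solution of \eqref{eq:main} in }D .
\end{gathered}
\end{equation}
By (R1) and (R2), $u$ is continuous on $\R^2$.

\begin{lemma}[Decay]
\label{lem:decay}
$|x|^\beta u(x)\to0$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Write $r=|x|$ and $M(R)=\max_{|x|=R}u$. Fix $k\in(\alpha,\beta)$ and let $\psi=mr^{-k}+\eps r^{-\alpha}$, with
$m\geq0$ and $\eps>0$. We have $\alpha\psi\leq r|\psi'|\leq\beta\psi$, and
\begin{equation*}
-(p-1)(r^{-j})''-r^{-1}(r^{-j})'=(p-1)j(\beta-j)\,r^{-j-2}\qquad\mbox{for every }j .
\end{equation*}
Hence $-\Delta_p\psi\geq c_kr^{-p}\psi^{p-1}$, with $c_k>0$ independent of $m$ and $\eps$. As $p^*-p=p/\alpha$,
by (R1) there is $R_k$ such that $u^{p^*-p}<c_kr^{-p}$ for $r\geq R_k$.

Take $R\geq R_k$ and $m=M(R)R^k$. The quotient $u/\psi$ is less than $1$ for $r=R$ and tends to $0$ at
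infinity. If its supremum $t$ over $\{r\geq R\}$ exceeded $1$, it would be attained at a point of $D$ with
$r>R$ and $\nabla u=t\nabla\psi\neq0$. There $u$ is smooth and
\begin{equation*}
u^{p^*-1}=-\Delta_pu\geq-\Delta_p(t\psi)\geq c_kr^{-p}u^{p-1},
\end{equation*}
against the choice of $R_k$. Letting $\eps\to0$, we find
\begin{equation}
\label{eq:first-decay}
u(x)\leq M(R)\,(R/|x|)^k\qquad\mbox{for }|x|\geq R\geq R_k .
\end{equation}
We may thus assume that $M(R)>0$ for all large $R$.

Choose $R_j\to\infty$ along which $M(2R)/M(R)$ tends to its upper limit, and put $h_j=u(R_j\,\cdot)/M(R_j)$ on
$\{|x|>1\}$. These functions are bounded by $1$, and $\Delta_ph_j\to0$ uniformly on $\{h_j>0\}$. By (R2) a
subsequence converges locally uniformly to a function $h$ which is $p$-harmonic on $\{h>0\}$. Since
\eqref{eq:first-decay} holds for each $k\in(\alpha,\beta)$, we have $h\leq|x|^{-\beta}$. The function
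$|x|^{-\beta}$ is $p$-harmonic and has no critical points, so by the classical strong maximum principle the set
$\{h=|x|^{-\beta}\}$ is open, as well as closed, in $\{|x|>1\}$. But $h$ has a zero on $\{|x|=2\}$, because all
large circles meet $\R^2\setminus D$. The set is therefore empty, and
\begin{equation*}
\limsup_{R\to\infty}\frac{M(2R)}{M(R)}=\max_{|x|=2}h<2^{-\beta}.
\end{equation*}
The lemma follows by iteration.
\end{proof}

\subsection*{The tangent bubble}

We set
\begin{equation*}
v=\kappa\,u^{-1/\alpha}\ \mbox{ in }D,\qquad v=+\infty\ \mbox{ in }\R^2\setminus D .
\end{equation*}
Then $v:\R^2\to(0,\infty]$ is continuous and has a positive minimum. Since $\beta=\alpha p'$,
Lemma \ref{lem:decay} shows that
\begin{equation}
\label{eq:proper}
\big\{v\leq L(1+|x|^{p'})\big\}\ \mbox{ is a compact subset of $D$, for every }L>0 .
\end{equation}
In $D$ we define
\begin{equation*}
F=|\nabla v|^{p-2}\nabla v,\qquad P=\frac1v\Big(1+\frac{|F|^{p'}}{p'}\Big).
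\end{equation*}
Both are continuous. As $(\alpha+1)(p-1)=2/p'$ and $|\nabla v|^p=|F|^{p'}$,
\begin{equation*}
-\Delta_pu=(\alpha\kappa^\alpha)^{p-1}v^{-2/p'}\Big(\dv F-\frac2{p'}\frac{|F|^{p'}}v\Big),\qquad
u^{p^*-1}=\kappa^{2-\alpha}v^{\alpha-2}.
\end{equation*}
With our choice of $\kappa$, the equation becomes
\begin{equation}
\label{eq:v}
\dv F=2P\qquad\mbox{in }D .
\end{equation}
For the bubble $V_b$, $b=(y,\lambda)$, the corresponding quantities are $F_b=(x-y)/\lambda$ and the
constant $1/\lambda$, because
\begin{equation}
\label{eq:Vb}
V_b=\lambda\Big(1+\frac{|F_b|^{p'}}{p'}\Big).
\end{equation}
So $V_b$ solves \eqref{eq:v}. Moreover, $V_b$ and $v$ have the same value and the same gradient at $x\in D$ if
and only if
\begin{equation*}
b=b(x)=\big(y(x),\lambda(x)\big),\qquad y(x)=x-\frac{F(x)}{P(x)},\qquad \lambda(x)=\frac1{P(x)} .
\end{equation*}

We identify vectors with complex numbers, and put
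\begin{equation*}
f=\overline F,\qquad \varphi_b=v-V_b,\qquad w_b=\overline{F-F_b}.
\end{equation*}
For the tangent bubble at $x$ we write $\varphi^x=\varphi_{b(x)}$ and $w^x=w_{b(x)}$. Explicitly,
\begin{equation}
\label{eq:two-point}
w^x(z)=f(z)-f(x)-P(x)\,(\bar z-\bar x),
\end{equation}
which is jointly continuous in $(x,z)\in D\times D$.

\subsection*{The Beltrami-type system}

Where $F\neq0$ the function $v$ is analytic, and we consider the matrices
\begin{equation*}
A=I+(p-2)\frac{F\otimes F}{|F|^2},\qquad E=DF-PI .
\end{equation*}
With $\partial$ and $\bar\partial$ the usual complex derivatives,
\begin{equation}
\label{eq:E-complex}
\overline{E\xi}=(\partial f)\,\xi+(\bar\partial f-P)\,\bar\xi\qquad(\xi\in\C).
\end{equation}

\begin{prop}[The Beltrami-type system]
\label{prop:system}
We have $f\in W^{1,2}_{\rm loc}(D)$, the set $\{F=0\}$ has measure zero, and
\begin{equation}
\label{eq:distortion}
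|\bar\partial f-P|\leq\frac{2-p}p\,|\partial f|\qquad\mbox{on }\{F\neq0\}.
\end{equation}
There is a measurable $\mu$ on $\C$ with $|\mu|\leq\frac{2-p}p$ such that, for
$\LL=\bar\partial-\mu\,\partial$ and every $b=(y,\lambda)\in\HH$,
\begin{equation*}
\LL w_b=P-\frac1\lambda\qquad\mbox{a.e.\ in }D .
\end{equation*}
Moreover, uniformly for the point and the parameter in compact subsets of $D$ and $\HH$,
\begin{equation}
\label{eq:bounds}
\Big|P-\frac1\lambda\Big|\leq C\big(|w_b|+|\varphi_b|\big),\qquad |\nabla\varphi_b|\leq C|w_b| .
\end{equation}
\end{prop}

\begin{proof}
The regularity of $f$ follows from \eqref{eq:v} and (R3). Since $DF=0$ a.e.\ on $\{F=0\}$, while $\dv F>0$, this
set is null. Outside it $DF=|\nabla v|^{p-2}A\,D^2v$, so that
\begin{equation}
\label{eq:E}
E=AT,\qquad T=|\nabla v|^{p-2}D^2v-PA^{-1},
\end{equation}
with $T$ symmetric, and $\tr E=0$ by \eqref{eq:v}. Hence
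\begin{equation*}
E=A^{1/2}\big(A^{1/2}TA^{1/2}\big)A^{-1/2},
\end{equation*}
where the middle factor is symmetric and traceless, that is, a multiple of a reflection. The eigenvalues of $A$
are $1$ and $p-1$. Thus either $E=0$, or $E$ reverses orientation and the ratio of its singular values is at most
$\frac1{p-1}$. By \eqref{eq:E-complex} this is \eqref{eq:distortion}. We take $\mu=(\bar\partial f-P)/\partial f$
where this is defined, and $\mu=0$ elsewhere. Then $\LL f=P$ and $\LL\bar z=1$, which gives the equation for $w_b$.

By \eqref{eq:Vb},
\begin{equation*}
v\Big(P-\frac1\lambda\Big)=\frac{|F|^{p'}-|F_b|^{p'}}{p'}-\frac{\varphi_b}\lambda ,
\end{equation*}
whence the first bound. For the second, note that
\begin{equation}
\label{eq:grad-phi}
\nabla\varphi_b=|F|^{p'-2}F-|F_b|^{p'-2}F_b ,
\end{equation}
and that $\xi\mapsto|\xi|^{p'-2}\xi$ is locally Lipschitz because $p'>2$.
\end{proof}

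We fix once and for all a quasiconformal homeomorphism $\chi$ of $\C$ with $\LL\chi=0$. It preserves
orientation, and it is quasisymmetric: there is an increasing homeomorphism $\eta$ of $[0,\infty)$ such that
\begin{equation}
\label{eq:qs}
|\chi(z_1)-\chi(z_0)|\leq\eta\Big(\frac{|z_1-z_0|}{|z_2-z_0|}\Big)\,|\chi(z_2)-\chi(z_0)|\qquad(z_2\neq z_0).
\end{equation}
By Stoilow's factorisation, every $W^{1,2}_{\rm loc}$ solution of $\LL g=0$ in an open set is a holomorphic
function of $\chi$. For these facts see \cite[Chapters 3 and 5]{AIM}.

\subsection*{The modified stress field}

The next lemma is the reduction of \cite[Section 2]{M2}, adapted to the pair $(w^x,\varphi^x)$. We include the
proof, as we need constants which are uniform in $x$.

\begin{lemma}[Representation]
\label{lem:repr}
Let $K\subset D$ be compact. There are $\rho,C>0$ such that for every $x\in K$, in $B_\rho(x)\subset D$,
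\begin{equation*}
w^x=\RR+\omega\varphi^x,\qquad \RR=e^s\,H\circ\chi ,
\end{equation*}
where $H$ is holomorphic, $H(\chi(x))=0$, and $\omega,s$ are continuous with $|\omega|,|s|\leq1$. Furthermore
\begin{equation}
\label{eq:gronwall}
|\varphi^x(z)|\leq C|z-x|\max_{[x,z]}|\RR|\qquad\mbox{for }z\in B_\rho(x).
\end{equation}
\end{lemma}

\begin{proof}
We drop the superscript $x$. By Proposition \ref{prop:system}, for $\rho$ small,
\begin{equation*}
\LL w=a_1w+a_2\varphi,\qquad \LL\varphi=a_3w\qquad\mbox{in }B_\rho(x),
\end{equation*}
with measurable $a_j$ bounded independently of $x\in K$ and of $\rho$. Let $\mathcal C$ and $\mathcal S$ be the
Cauchy and Beurling transforms, and put $\mathcal T=\mathcal C(I-\mu\mathcal S)^{-1}$, where $\mu$ and the datum
are cut off outside $B_\rho(x)$. For some $q>2$ the operator $I-\mu\mathcal S$ is invertible on $L^q$, see
\cite[Chapter 5]{AIM}. Hence $\mathcal T$ is a right inverse of $\LL$ which maps $L^\infty(B_\rho(x))$ into
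$W^{1,q}(B_\rho(x))$, and $\|\mathcal Tg\|_\infty\leq C\rho\|g\|_\infty$.

For $\rho$ small, the map $\omega\mapsto\mathcal T(a_2+a_1\omega-a_3\omega^2)$ is therefore a contraction of the
closed unit ball of $L^\infty(B_\rho(x))$. Let $\omega$ be its fixed point and $\RR=w-\omega\varphi$. Then
$\RR\in W^{1,2}_{\rm loc}$ and
\begin{equation*}
\LL\RR=(a_1-a_3\omega)\RR+\big(a_2+a_1\omega-a_3\omega^2-\LL\omega\big)\varphi=(a_1-a_3\omega)\RR .
\end{equation*}
With $s=\mathcal T(a_1-a_3\omega)$ we have $|s|\leq1$, for $\rho$ small, and $\LL(e^{-s}\RR)=0$. This gives $H$,
which vanishes at $\chi(x)$ since $w(x)=\varphi(x)=0$. Finally $|\nabla\varphi|\leq C(|\RR|+|\varphi|)$ by
\eqref{eq:bounds}, and Gronwall's inequality on the segment $[x,z]$ yields \eqref{eq:gronwall}.
\end{proof}

If $g$ is continuous and has no zeros on a Jordan curve $\Gamma$, we denote by $\wind_\Gamma g$ its winding
number about the origin, with $\Gamma$ oriented counterclockwise.

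\begin{lemma}[Order of contact]
\label{lem:contact}
\leavevmode
\begin{enumerate}
\item[(i)] For every $x\in D$ there are an integer $n(x)\geq1$ and $\Theta\in\C\setminus\{0\}$ such that, as
$z\to x$,
\begin{equation}
\label{eq:contact}
w^x(z)=\big(\Theta+o(1)\big)\big(\chi(z)-\chi(x)\big)^{n(x)},\qquad
|\varphi^x(z)|\leq C|z-x|\,|w^x(z)| .
\end{equation}
\item[(ii)] For every $b\in\HH$, no zero of $\varphi_b$ is a local maximum or a local minimum.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If the function $H$ of Lemma \ref{lem:repr} vanishes identically, then $\varphi^x=0$ near $x$ by
\eqref{eq:gronwall}. Otherwise let $n(x)$ be the order of its zero at $\chi(x)$. By \eqref{eq:qs},
$\max_{[x,z]}|\RR|\leq C|\RR(z)|$ for $z$ near $x$, and \eqref{eq:contact} follows from \eqref{eq:gronwall}.

To exclude the first alternative, fix $b$ and let $O$ be the interior of $\{\varphi_b=0\}$. At a point
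$x\in D\cap\partial O$ we would have $b(x)=b$ and the second alternative. Then $w_b\neq0$ in a punctured
neighbourhood of $x$, although $w_b=0$ in $O$. Thus $O$ is empty or equal to $D$, and the latter is impossible
because $v\to\infty$ at the points of $\partial D\neq\emptyset$.

(ii) At such a zero $x$ we would have $b=b(x)$. By \eqref{eq:grad-phi} and strict monotonicity,
$\nabla\varphi_b\cdot(F-F_b)>0$ wherever $w_b\neq0$. So by (i), $x$ is an isolated zero of $\nabla\varphi_b$, and
the index of this field at $x$ is that of $F-F_b=\overline{w_b}$, namely $-n(x)$. The extremum is then strict.
For small $\eps>0$, the outer boundary of the component of $\{|\varphi_b|<\eps\}$ containing $x$ is a small $C^1$
Jordan curve around $x$, to which $\nabla\varphi_b$ is normal. The index is therefore $+1$, a contradiction.
\end{proof}

\section{Umbilic points and their index}
\label{sec:index}

We call $x\in D$ \emph{umbilic} if $n(x)\geq2$. In this section we count the umbilic points enclosed by a
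curve. If $F$ is differentiable at $x$, then $w^x(x+\delta)/\delta$ tends to $\overline{E(x)e_1}$ as
$\delta\to0^+$, where $e_1=(1,0)$. Since no derivative is available at the zeros of $F$, we keep $\delta$
positive. The following lemma shows that the choice of a small $\delta$ is immaterial.

\begin{lemma}[Simple contact]
\label{lem:simple}
Given a compact set $K\subset D$ and $\Lambda>1$, there is $r_0>0$ with the following property. If $x\in K$,
$0<r\leq r_0$ and
\begin{equation}
\label{eq:simple}
\max_{\overline{B_r(x)}}|w^x|<\Lambda\min_{\partial B_r(x)}|w^x|,\qquad \wind_{\partial B_r(x)}w^x=1,
\end{equation}
then $n(x)=1$, and $w^x(z)\neq0$ for $0<|z-x|\leq r$.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{lem:repr}, with $r_0<\rho$. Let $m$ be the minimum in \eqref{eq:simple}. By
\eqref{eq:bounds}, $|\varphi^x|\leq Cr\Lambda m\leq m/2$ on the disc if $r_0$ is small. On $\partial B_r(x)$ we then
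have $m/2\leq|\RR|\leq2\Lambda m$, and $\RR$ has winding number $1$. By the argument principle,
\begin{equation*}
H(\zeta)=\big(\zeta-\chi(x)\big)H_1(\zeta),
\end{equation*}
where $H_1$ has no zeros in $\chi(\overline{B_r(x)})$. In particular $n(x)=1$.

By \eqref{eq:qs}, the values of $|H_1|$ on the boundary of this set differ at most by the factor
$4e^2\Lambda\,\eta(1)$. By the maximum principle for $H_1$ and $1/H_1$, the same holds inside. Using \eqref{eq:qs}
again, $\max_{[x,z]}|\RR|\leq C_\Lambda|\RR(z)|$ for $|z-x|\leq r$, with $C_\Lambda$ depending only on $\Lambda$ and
$\eta$. Now \eqref{eq:gronwall} gives $|\varphi^x(z)|\leq CC_\Lambda r\,|\RR(z)|$. For $r_0$ small this implies
$|w^x(z)|\geq\frac12|\RR(z)|>0$ when $z\neq x$.
\end{proof}

\begin{prop}[The number of umbilic points]
\label{prop:index}
Umbilic points have no accumulation point in $D$. Let $\Gamma\subset D$ be a smooth Jordan curve containing
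none of them. Then for all small $\delta>0$ the function $g_\delta(x)=w^x(x+\delta)$ has no zeros on $\Gamma$, and
\begin{equation*}
\wind_\Gamma g_\delta=\sum_{x\ {\rm inside}\ \Gamma}\big(n(x)-1\big)\geq0 .
\end{equation*}
\end{prop}

\begin{proof}
Fix $x_0\in D$, write $n=n(x_0)$, and normalise $\chi(x_0)=0$.

\emph{Near a point with $n=1$.} By \eqref{eq:contact} and \eqref{eq:qs}, condition \eqref{eq:simple} holds at
$x_0$ for all small $r$, with a fixed $\Lambda$. Choose one such $r$, below the threshold of
Lemma \ref{lem:simple} for a compact neighbourhood of $x_0$. By continuity, \eqref{eq:simple} holds with the
same $r$ for all $x$ near $x_0$. Hence the non-umbilic points form an open set, and for each compact subset of
it $g_\delta$ has no zeros there when $\delta$ is small.

\emph{Near a point with $n\geq2$.} Fix $\theta\in(0,1)$ so small that
\begin{equation*}
|(1+\tau)^n-1-n\tau|\leq\frac n4|\tau|\qquad\mbox{for }\tau\in\C,\ |\tau|\leq\eta(\theta).
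\end{equation*}
Let $|x-x_0|=r$ and $|z-x|\leq\theta r$, and put $\tau=\chi(z)/\chi(x)-1$. By \eqref{eq:qs},
\begin{equation*}
|\tau|\leq\eta(\theta),\qquad\mbox{and}\qquad |\tau|\geq\frac1{\eta(1/\theta)}\quad\mbox{if }|z-x|=\theta r .
\end{equation*}
From \eqref{eq:two-point},
\begin{equation*}
w^x(z)=w^{x_0}(z)-w^{x_0}(x)-\big(P(x)-P(x_0)\big)(\bar z-\bar x),
\end{equation*}
and $|P(x)-P(x_0)|\leq C|\chi(x)|^n$ by \eqref{eq:bounds} and \eqref{eq:contact}. Hence, uniformly as $r\to0$,
\begin{equation*}
w^x(z)=\Theta\,\chi(x)^n\big((1+\tau)^n-1+o(1)\big).
\end{equation*}
In particular, for $r$ small and $|z-x|=\theta r$,
\begin{equation}
\label{eq:near-umbilic}
w^x(z)=n\,\Theta\,\chi(x)^{n-1}\big(\chi(z)-\chi(x)\big)(1+\epsilon),\qquad|\epsilon|\leq\tfrac12 .
\end{equation}
The last two formulas show that \eqref{eq:simple} holds on $B_{\theta r}(x)$, with $\Lambda$ independent of $r$.
By Lemma \ref{lem:simple}, for $r$ small, the circle $\partial B_r(x_0)$ contains no umbilic point, and $g_\delta$
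has no zeros on it for $0<\delta\leq\theta r$. So $x_0$ is an isolated umbilic point. The function
$x\mapsto\chi(x+\theta r)-\chi(x)$ has no zeros in $\C$, hence winding number $0$ on this circle. By homotopy
in $\delta$ and \eqref{eq:near-umbilic},
\begin{equation*}
\wind_{\partial B_r(x_0)}g_\delta=\wind_{\partial B_r(x_0)}g_{\theta r}=n-1\qquad(0<\delta\leq\theta r).
\end{equation*}

\emph{Conclusion.} Since $D$ is simply connected, it contains the closed region bounded by $\Gamma$. The umbilic
points form a closed discrete subset of $D$, so finitely many lie in this region. Remove small disjoint discs
centred at them. For $\delta$ small, $g_\delta$ is continuous and has no zeros on what remains, and the formula
follows from the additivity of the winding number.
\end{proof}

\section{Comparison with the bubbles near the boundary}
\label{sec:boundary}

We now compute $\wind_\Gamma g_\delta$ when $\Gamma$ is a level curve of $v$ at a high level. By
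\eqref{eq:proper}, for each $b$ the set $\{v\leq V_b\}$ is a compact subset of $D$. The open set
$\{v>V_b\}\subset\R^2$ thus has exactly one unbounded component. We call its bounded components the
\emph{islands} of $b$. Every component of $\R^2\setminus D$ is unbounded and lies in $\{v>V_b\}$, so the closure
of an island is a compact subset of $D$.

The function $(\xi,\lambda)\mapsto\lambda\,|\xi/\lambda|^{p'}$ is convex on $\HH$. Therefore
\begin{equation}
\label{eq:convex}
b\mapsto V_b(x)\ \mbox{ is convex on $\HH$, for every }x\in\R^2 .
\end{equation}
This allows us to run the classical sweeping argument along straight lines of $\HH$.

\begin{lemma}[Sweeping]
\label{lem:sweep}
Let $b_0,b_1\in\HH$.
\begin{enumerate}
\item[(i)] The closure of every component of $\{v<V_{b_0}\}$ meets $\{v\leq V_{b_1}\}$.
\item[(ii)] The closure of every island of $b_0$ meets $\{V_{b_0}\leq V_{b_1}\}$.
\end{enumerate}
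\end{lemma}

\begin{proof}
Let $b_t=(y_t,\lambda_t)=(1-t)b_0+tb_1$.

(i) Suppose that $v>V_{b_1}$ on the closure of a component $N$. On $\partial N$ we have $v=V_{b_0}$, and so
$v>V_{b_t}$ for $0<t\leq1$, by \eqref{eq:convex}. The minimum of $v-V_{b_t}$ over $\overline N$ is negative for
$t=0$ and positive for $t=1$. It vanishes for some $t\in(0,1)$, and is then attained in $N$. This contradicts
Lemma \ref{lem:contact}(ii).

(ii) Suppose that $V_{b_1}<V_{b_0}$ on the closure of an island $G$. Let $(t_*,0]$ be the interval of those
$t\leq0$ for which $\lambda_t>0$. By \eqref{eq:convex},
\begin{equation}
\label{eq:extrapolate}
V_{b_t}\geq V_{b_0}+|t|\,(V_{b_0}-V_{b_1})>V_{b_0}\qquad\mbox{on }\overline G,\quad t_*<t<0 .
\end{equation}
We claim that $V_{b_t}\to\infty$ uniformly on $\overline G$ as $t\to t_*$. If $t_*=-\infty$, this follows from
\eqref{eq:extrapolate}. Otherwise $\lambda_t\to0$ and $|y_t-y_{t_*}|=O(\lambda_t)$, so that
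$V_{b_t}(y_{t_*})\to0$. By \eqref{eq:extrapolate} we get $y_{t_*}\notin\overline G$, and the claim follows from
\eqref{eq:bubble}.

Consequently the maximum of $v-V_{b_t}$ over $\overline G$, which is positive for $t=0$, vanishes for some $t<0$.
It is attained in $G$, because $v=V_{b_0}<V_{b_t}$ on $\partial G$. Again this contradicts
Lemma \ref{lem:contact}(ii).
\end{proof}

\begin{lemma}[Degenerating bubbles]
\label{lem:degenerate}
Let $\lambda_*=\frac12\min v$. There is a compact set $\mathcal K\subset\HH$ such that, for
$b=(y,\lambda)\in\HH\setminus\mathcal K$:
\begin{enumerate}
\item[(i)] the set $\{v<V_b\}$ has at most one component;
\item[(ii)] if $b$ has an island, then $\lambda<\lambda_*$ and the island contains $y$.
\end{enumerate}
In particular such a $b$ has at most one island.
\end{lemma}

\begin{proof}
It suffices to show that a sequence $b_j=(y_j,\lambda_j)$ leaving every compact subset of $\HH$ has a subsequence
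along which (i) and (ii) hold. We may assume that $V_{b_j}\to\infty$ locally uniformly in $\R^2\setminus\{z\}$ for
some point $z$. Indeed, along a subsequence either $b_j\to(z,0)$, or $V_{b_j}\to\infty$ locally uniformly in the
whole plane.

Let $b_*=(z,\lambda_*)$ and $K=\{v\leq V_{b_*}\}$. Since $V_{b_*}(z)=\lambda_*<v(z)$, the compact set $K$ lies in
the connected open set $D\setminus\{z\}$. Choose a compact connected set $K'$ with
$K\subset K'\subset D\setminus\{z\}$. For large $j$,
\begin{equation}
\label{eq:Kprime}
V_{b_j}>\max\{v,V_{b_*}\}\qquad\mbox{on }K'.
\end{equation}
Thus $K'$ lies in one component of $\{v<V_{b_j}\}$. By Lemma \ref{lem:sweep}(i) the closure of every component
meets $K'$, which proves (i).

By \eqref{eq:Kprime} the set $Y=\{V_{b_j}\leq V_{b_*}\}$ does not meet $K$, so $v>V_{b_*}\geq V_{b_j}$ on $Y$. By
Lemma \ref{lem:sweep}(ii), each island of $b_j$ therefore contains a component of $Y$. Write
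$c_j=(p'\lambda_j^{p'-1})^{-1/p'}$, and define $c_*$ likewise.

If $\lambda_j<\lambda_*$, then $c_j>c_*$ and $Y$ is given by
\begin{equation*}
c_j|x-y_j|\leq\big(\lambda_*-\lambda_j+(c_*|x-z|)^{p'}\big)^{1/p'} .
\end{equation*}
The right-hand side is $c_*$-Lipschitz in $x$. Hence $Y$ is star-shaped with respect to $y_j$, and each island
contains $y_j$. If $\lambda_j\geq\lambda_*$, then $c_j\leq c_*$ and $Y$ is given by
\begin{equation*}
c_*|x-z|\geq\big(\lambda_j-\lambda_*+(c_j|x-y_j|)^{p'}\big)^{1/p'} .
\end{equation*}
Now the right-hand side is $c_j$-Lipschitz, so with each of its points $Y$ contains a half-line directed away
from $z$. All components of $Y$ are unbounded, and there is no island.
\end{proof}

\begin{prop}[The winding number on a high level curve]
\label{prop:boundary}
For $t$ large, $\{v=t\}$ is a nonempty finite union of disjoint smooth Jordan curves. If $\Gamma$ is one of them,
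then $\Gamma$ contains no umbilic point, and
\begin{equation*}
\wind_\Gamma g_\delta=-2\qquad\mbox{for all small }\delta>0 .
\end{equation*}
\end{prop}

\begin{proof}
If $b(x)\in\mathcal K$, then $v(x)=V_{b(x)}(x)\leq L(1+|x|^{p'})$ for a fixed $L$. By \eqref{eq:proper} there is
$t_0>\min v$ such that $b(x)\notin\mathcal K$ on the open set $D_0=D\cap\{v>t_0\}$.

\emph{The contact is a nondegenerate saddle.} Let $x\in D_0$ with $F(x)\neq0$. Near $x$ the function $\varphi^x$
is analytic, and it is not identically zero by Lemma \ref{lem:contact}(i). Being the difference of two solutions of
\eqref{eq:v}, it solves a linear elliptic equation whose principal part at $x$ is a multiple of $A(x)$. Its first
nonzero Taylor polynomial at $x$, of degree $m\geq2$, is therefore harmonic after a linear change of variables. So
there are $2m$ short segments issuing from $x$ along which $\varphi^x$ is alternately positive and negative.

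Take two of the positive segments, and two negative ones which separate them. By
Lemma \ref{lem:degenerate}(i), initial pieces of the negative segments can be completed to a Jordan curve in
$\{\varphi^x<0\}\cup\{x\}$. The two positive segments lie on opposite sides of it. Hence the $m$ positive segments
belong to distinct components of $\{v>V_{b(x)}\}$. By Lemma \ref{lem:degenerate}(ii) it follows that $m=2$, that one
positive segment lies in the unbounded component and the other in an island $G_x\ni y(x)$, and that
$\lambda(x)<\lambda_*$.

Thus $P>1/\lambda_*$ on a dense subset of $D_0$, and $P\geq1/\lambda_*$ on $D_0$. At a zero of $F$, however,
$P=1/v<1/\lambda_*$. So $F\neq0$ throughout $D_0$, and the description above applies at each of its points. For
$t>t_0$ the compact set $\{v=t\}$ is then a nonempty finite union of smooth Jordan curves. Let $\Gamma$ be one of
them.

For $x\in\Gamma$, formula \eqref{eq:E} gives
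\begin{equation}
\label{eq:hessian}
E(x)=|\nabla v(x)|^{p-2}A(x)\,D^2\varphi^x(x),
\end{equation}
since $DF_{b(x)}=P(x)I$. As $m=2$, we have $E(x)\neq0$, and hence $\partial f(x)\neq0$ by \eqref{eq:E-complex} and
\eqref{eq:distortion}. The differential of $w^x$ at $x$ is $\xi\mapsto\overline{E(x)\xi}$, which is invertible and
preserves orientation. Therefore $n(x)=1$.

\emph{The direction of the island.} For $x\in\Gamma$ the matrix $D^2\varphi^x(x)$ has one positive and one negative
eigenvalue. Let $\iota(x)$ be the unit eigenvector for the positive one such that $x+s\,\iota(x)\in G_x$ for small
$s>0$. We claim that
\begin{equation}
\label{eq:iota}
\iota\mbox{ is continuous on $\Gamma$, and }\wind_\Gamma\iota=1 .
\end{equation}
The vector $-\iota(x)$ points into the unbounded component, so $x$ is joined to infinity by a path avoiding $G_x$.
Hence $z\mapsto\arg(z-x)$ has a continuous branch on $G_x$. Let $\vartheta(x)\in\R$ be its value at $y(x)$ minus its
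value at $x+s\,\iota(x)$, for small $s>0$. Then
\begin{equation}
\label{eq:lift}
\frac{y(x)-x}{|y(x)-x|}=e^{i\vartheta(x)}\iota(x).
\end{equation}

Fix $x\in\Gamma$. For $x'\in\Gamma$ near $x$, let $\tilde\iota(x')$ be the continuous choice of a unit eigenvector for
the positive eigenvalue with $\tilde\iota(x)=\iota(x)$. As $(x',z)\mapsto\varphi^{x'}(z)$ is smooth near $(x,x)$, there
is $s_0>0$ such that
\begin{equation*}
\varphi^{x'}\big(x'+s\,\tilde\iota(x')\big)>0\qquad\mbox{for }0<s\leq s_0\mbox{ and $x'$ near }x .
\end{equation*}
Join $x+s_0\iota(x)$ to $y(x)$ by a path in $G_x$. A fixed neighbourhood of this path lies in $\{\varphi^{x'}>0\}$ for
$x'$ near $x$. Adding two short segments, we obtain a path in that set from $x'+s_0\tilde\iota(x')$ to $y(x')$. This
shows that $\tilde\iota(x')=\iota(x')$. Computing $\vartheta(x')$ along this path, we also see that
$\vartheta(x')\to\vartheta(x)$ as $x'\to x$.

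So $\iota$ and the real function $\vartheta$ are continuous on $\Gamma$. By \eqref{eq:lift}, $\iota$ has the same
winding number as $y(x)-x=-F(x)/P(x)$. The latter is a nonvanishing normal field along a smooth Jordan curve, and
\eqref{eq:iota} follows.

\emph{The winding number.} By \eqref{eq:E-complex} and \eqref{eq:distortion}, for every continuous nonvanishing field
$\xi$ on $\Gamma$,
\begin{equation}
\label{eq:wind-E}
\wind_\Gamma\overline{E\xi}=\wind_\Gamma\partial f+\wind_\Gamma\xi .
\end{equation}
By \eqref{eq:hessian}, $E\iota$ is a positive multiple of $A\iota$, so $E\iota\cdot\iota>0$ and
$\wind_\Gamma E\iota=1$. Taking $\xi=\iota$ in \eqref{eq:wind-E} gives $-1=\wind_\Gamma\partial f+1$. Taking then
$\xi=e_1$ gives
\begin{equation*}
\wind_\Gamma\overline{Ee_1}=\wind_\Gamma\partial f=-2 .
\end{equation*}
Since $F$ is smooth near $\Gamma$, we have $g_\delta/\delta\to\overline{Ee_1}$ uniformly on $\Gamma$ as
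$\delta\to0^+$, and the proof is complete.
\end{proof}

\section{Liouville-type theorems}
\label{sec:liouville}

Propositions \ref{prop:index} and \ref{prop:boundary} contradict each other. Assumption \eqref{eq:H} is therefore
never satisfied, and we have proved the following.

\begin{prop}[Positive solutions]
\label{prop:positive}
Problem \eqref{eq:main} has no positive solution in a simply connected domain different from $\R^2$.
\end{prop}

Since no regularity or boundedness of the domain was used, we can apply this to nodal domains, that is, to the
components of $\{u\neq0\}$.

\begin{lemma}[An innermost nodal domain]
\label{lem:innermost}
Let $\Omega\subset\R^2$ be a simply connected domain, possibly the whole plane, and let $u\not\equiv0$ solve
\eqref{eq:main}. Then $u$ has a simply connected nodal domain $D$, and the restriction of $|u|$ to $D$ is a
positive solution of \eqref{eq:main} in $D$.
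\end{lemma}

\begin{proof}
By (R1) and (R2), $u$ is continuous on $\R^2$ and tends to zero at infinity. If $D$ is a nodal domain, the
functions $(|u|-\eps)^+\mathbf 1_D$ have compact support in $D$ and converge to $|u|\mathbf 1_D$ in
$\DR^{1,p}(\R^2)$ as $\eps\to0$. So $|u|\mathbf 1_D\in\DR_0^{1,p}(D)$ is a positive solution in $D$. Testing the
equation with it and using Sobolev's inequality, we find
\begin{equation*}
\int_D|\nabla u|^p\,dx=\int_D|u|^{p^*}dx\geq S^{2/p}.
\end{equation*}
Hence there are finitely many nodal domains.

Suppose that a nodal domain $D_1$, on which $u>0$ say, is not simply connected. Then it contains a Jordan curve whose
interior $O_1$ is not contained in $D_1$. We have $\overline{O_1}\subset\Omega$. If $u\geq0$ in $O_1$, then $u$ is
$p$-superharmonic there and positive on the boundary, hence positive in $O_1$, which would give $O_1\subset D_1$. So
$u$ is negative somewhere in $O_1$, and $O_1$ contains a nodal domain $D_2$.

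If $D_2$ is not simply connected, we repeat the construction and obtain $O_2\subset O_1$ and $D_3\subset O_2$, and so
on. The $D_j$ are distinct, because $D_j\not\subset O_j$ while $D_l\subset O_j$ for $l>j$. The process must therefore
stop.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonex}]
If $u\not\equiv0$, the nodal domain $D\subset\Omega\neq\R^2$ given by Lemma \ref{lem:innermost} contradicts
Proposition \ref{prop:positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Proposition \ref{prop:positive}, the nodal domain given by Lemma \ref{lem:innermost} is $\R^2$. Thus $u$ or $-u$ is
positive. By \cite[Corollary 1.3]{Vetois}, for $1<p<2$ the positive solutions in $\DR^{1,p}(\R^2)$ are exactly the
bubbles $U_b$.
\end{proof}

\section{Blow-up analysis and quantisation}
\label{sec:compact}

Only the identification of the profiles remains to be done, as the decomposition itself is known.

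\begin{proof}[Proof of Theorem \ref{thm:compact}]
By \cite[Theorem D]{M1}, along a subsequence there are a critical point $u_0$ of $J_\Omega$, nontrivial solutions
$h_1,\dots,h_k$ of \eqref{eq:main} in $\R^2$, scales $\eps_n^i\to0$ and points $x_n^i\in\Omega$ with
$\dist(x_n^i,\partial\Omega)/\eps_n^i\to\infty$, such that
\begin{gather*}
u_n-u_0-\sum_{i=1}^k(\eps_n^i)^{-\alpha}\,h_i\Big(\frac{\cdot-x_n^i}{\eps_n^i}\Big)\to0
\qquad\mbox{in }\DR^{1,p}(\R^2),\\
c=J_\Omega(u_0)+\sum_{i=1}^k\int_{\R^2}\frac{|\nabla h_i|^p}p-\frac{|h_i|^{p^*}}{p^*}\,dx .
\end{gather*}
By Theorem \ref{thm:class}, $h_i=\sigma_iU_{(y^i,\lambda^i)}$ with $\sigma_i\in\{\pm1\}$. The $i$-th rescaled profile is
then $\sigma_iU_{b_n^i}$, where
\begin{equation*}
b_n^i=\big(x_n^i+\eps_n^iy^i,\ \eps_n^i\lambda^i\big),
\end{equation*}
and these parameters have the stated properties for large $n$. The bubbles are extremals of Sobolev's
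inequality \cite{Aubin,Talenti}, so $\|\nabla U_b\|_p^p=\|U_b\|_{p^*}^{p^*}=S^{2/p}$. Each profile thus carries the energy
\begin{equation*}
\Big(\frac1p-\frac1{p^*}\Big)S^{2/p}=\frac12\,S^{2/p}.
\end{equation*}
If $\Omega$ is simply connected and $a=0$, then $u_0=0$ by Theorem \ref{thm:nonex}.
\end{proof}

\end{document}
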